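\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\lec}{\lesssim}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmR}{Theorem R}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}
\title[Minimal blow-up wave maps bounce]{Minimal blow-up wave maps bounce in the weak coupling limit of the equivariant Faddeev model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe how the $2+1$-dimensional Faddeev model, as its coupling constant $\ep$ tends to zero, continues a degree-zero corotational wave map of least blow-up energy past the singularity. The collapse stops at a scale no smaller than a multiple of $\ep^{2/3}$, and in every limit the bubble re-emerges immediately, at the same rate and with no loss of energy.
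\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and earlier results}
Solitons of the nonlinear $\sigma$ model can shrink to a point. To prevent this, Skyrme \cite{Sk} added to the action a term which is quartic in the derivatives, and Faddeev \cite{F} proposed the corresponding theory for maps into $\mathbb S^2$. For ${\bf n}:\R^{2+1}\to\mathbb S^2$, its action is
\[
\int_{\R^{2+1}}\frac12\,\p_\mu{\bf n}\cdot\p^\mu{\bf n}+\frac{\ep^2}{4}\,(\p_\mu{\bf n}\wedge\p_\nu{\bf n})\cdot(\p^\mu{\bf n}\wedge\p^\nu{\bf n})\,dx\,dt,
\]
where the coupling constant $\ep\ge0$ is a length. For corotational maps, i.e.,
\[
{\bf n}=(\sin u\cos\theta,\sin u\sin\theta,\cos u),\qquad u=u(t,r),
\]
the Euler--Lagrange system reduces (see \cite{GNZ}) to
\begin{equation}\label{fad}
\p_t\big(r(1+S)u_t\big)-\p_r\big(r(1+S)u_r\big)-\frac r2S_u\,(u_t^2-u_r^2)+\frac{\sin 2u}{2r}=0,
\end{equation}
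where $S=\ep^2r^{-2}\sin^2u$ and $S_u=\ep^2r^{-2}\sin 2u$. The conserved energy is $E_\ep=E_0+K_\ep$, with
\[
E_0[u]=\frac12\int_0^\infty\Big(u_t^2+u_r^2+\frac{\sin^2u}{r^2}\Big)r\,dr,\qquad
K_\ep[u]=\frac12\int_0^\infty S\,(u_t^2+u_r^2)\,r\,dr.
\]

When $\ep=0$, \eqref{fad} is the energy-critical wave map equation. It has the static solutions
\[
Q_\la(r)=2\arctan(r/\la),\qquad Q=Q_1,\qquad E_0[Q_\la]=2.
\]
Struwe \cite{St} showed that a singularity requires the concentration of such a bubble. Blow-up solutions were constructed by Krieger--Schlag--Tataru \cite{KST} and Rapha\"el--Rodnianski \cite{RR} and, in higher equivariance classes, by Rodnianski--Sterbenz \cite{RS}. When $\ep>0$, large smooth data have global smooth solutions, by the work of Creek \cite{C} and Geba--Grillakis \cite{GG}.

\subsection{Motivation and statement of the problem}
The Faddeev model is thus a conservative, Lorentz-invariant regularization of an equation which blows up. We ask what its solutions converge to, \emph{after} the blow-up time, when $\ep\to0$.

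One candidate is obtained by discarding the bubble and restarting the flow from the weak limit, as is customary for the harmonic map heat flow \cite{St85}. This loses energy. Another is obtained by reattaching the bubble. For the heat flow, this is the reverse bubbling of Topping \cite{T}, and for wave maps it was suggested by Jendrej--Lawrie--Rodriguez \cite{JLR}. The bubble could also remain hidden at the origin for some time and reappear later. For the mass-critical Schr\"odinger equation, the analogous question was studied by Merle \cite{M1,M2}, with the most complete answer at the minimal blow-up mass. We are not aware of a corresponding result for any singular wave map. Here we decide between these alternatives for the degree-zero blow-up solutions of minimal energy.

We write $\vec u=(u,u_t)$ and
\[
\|f\|^2=\int_0^\infty f^2\,r\,dr,\qquad \|f\|_H=\|f_r\|+\|f/r\|,\qquad \HH=H\times L^2(r\,dr).
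\]
Functions in $H$ vanish at $0$ and at $\infty$, and $\|f\|_{L^\infty}\le\|f\|_H$. For $\ep=0$, data in $\HH$ have a unique maximal solution with $\vec u\in C(I;\HH)$ and $u/r\in L^3_{loc}(I;L^6(\R^4))$, and this solution conserves $E_0$ (see \cite{SS,CKLS}). We call it a \emph{wave map}. It \emph{scatters} if it approaches, in $\HH$, a solution of the equation linearized at $0$.

C\^ote--Kenig--Lawrie--Schlag \cite{CKLS} proved that wave maps with $E_0<4$ are global and scatter. The threshold case was treated by Rodriguez, following the work of Jendrej--Lawrie \cite{JL} on higher equivariance classes.

\begin{thmR}[\cite{R}]
There exist wave maps with $E_0[u]=4$ whose maximal forward time of existence $T$ is finite. Each of them is defined on $(-\infty,T)$, scatters as $t\to-\infty$, and satisfies
\begin{equation}\label{rod}
\lim_{t\uparrow T}\big\|\vec u(t)-\iota\,(Q_{l(t)}-Q_{\mu_0},0)\big\|_{\HH}=0
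\end{equation}
for a sign $\iota$, a constant $\mu_0>0$, and a positive function $l$ with $l(t)\to0$ as $t\uparrow T$.
\end{thmR}

We call these the \emph{minimal blow-up solutions}. Discarding the bubble would continue them by the static map $\iota(\pi-Q_{\mu_0})$, whose energy is $2$.

\subsection{Main result}
By a \emph{smooth solution} of \eqref{fad} we mean a solution for which $u/r$ is a smooth radial function on $\R^{4+1}$, with compact spatial support on each bounded time interval.

\begin{thm}\label{main}
Let $u$ be a minimal blow-up solution, with $T$, $\iota$, $\mu_0$ as above. Let $u_n$ be smooth solutions of \eqref{fad} with coupling constants $0\le\ep_n\to0$. Assume that, for some $t_0<T$ and $M\ge0$,
\begin{equation}\label{hyp}
\vec u_n(t_0)\to\vec u(t_0)\ \text{ in }\HH,\qquad E_{\ep_n}[u_n]\le4+M\ep_n^{2/3}.
\end{equation}
Then every subsequence has a further subsequence with the following properties.

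i) $\vec u_n\to\vec U$ in $\HH$, uniformly on compact subsets of $\R\setminus\{T\}$. On $(-\infty,T)$ we have $U=u$. On $(T,\infty)$, $U$ is a wave map with $E_0[U]=4$ which scatters as $t\to\infty$.

ii) As $t\to T$ from either side,
\[
\big\|\vec U(t)-\iota\,(Q_{\la(t)}-Q_{\mu_0},0)\big\|_{\HH}\to0,\qquad \la(t)=\frac{(t-T)^2}{\mu_0\,\big|\log|t-T|\big|}.
\]

iii) There are constants $\tau,c,C>0$, numbers $\theta_n\to0$, and positive functions $\la_n\ge c\,\ep_n^{2/3}$ on $[T-\tau,T+\tau]$ such that
\[
\big\|\vec u_n(t)-\iota\,(Q_{\la_n(t)}-Q_{\mu_0},0)\big\|_{\HH}\le C|t-T|+\theta_n.
\]
If $\ep_n>0$ and $E_{\ep_n}[u_n]\le4+o(\ep_n^{2/3})$, then
\begin{equation}\label{minscale}
\liminf_{n\to\infty}\ \ep_n^{-2/3}\min\la_n\ \ge\ (\mu_0/6)^{1/3}.
\end{equation}
\end{thm}

Hence the bubble is never discarded and it never waits. The constant in \eqref{minscale} is optimal; see Remark \ref{sharp}.

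\begin{rem}
Sequences satisfying \eqref{hyp} exist for any choice of $u$, $t_0$, and $\ep_n$. Indeed, $u_t(t_0)\ne0$, as otherwise $u$ would blow up in both time directions. By slightly decreasing the velocity and then smoothing, we approximate $\vec u(t_0)$ by compactly supported data with $E_0<4$, and it is enough to let these converge slowly. Their solutions are global by \cite{GG,CKLS}. (The degree is immaterial in \cite{GG}, because of the finite speed of propagation and the symmetry $u\mapsto u+\pi$.) The energy condition also holds whenever $E_0\le4$ and $K_1\lec\ep_n^{-4/3}$ at time $t_0$. The choice $\ep_n=0$ covers the approximation of $u$ by wave maps with energy below the threshold.
\end{rem}

\begin{rem}
Together with Proposition \ref{reg} below, the theorem describes the limit $\ep\to0$ on the whole time axis for all data in $\HH$ with $E_0\le4$. It makes no claim about singularities of higher energy. We also do not prove that $U$ is independent of the subsequence. If minimal blow-up solutions are determined by $(T,\iota,\mu_0)$, then the theorem gives $U(T+t)=u(T-t)$ and the convergence of the full sequence.
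\end{rem}

\subsection{Strategy of the proof}
By symmetry and scaling, we may take $T=0$ and $\iota=\mu_0=1$. The configuration $Q_\la-Q$ has energy close to
\[
4-8\la+\frac{4\ep^2}{3\la^2},
\]
so both the outer bubble and the quartic term push $\la$ upwards. We construct functionals $\zeta\approx2\la|\log\la|$ and $b\approx\zeta'$ such that, on average in time,
\begin{equation}\label{ode}
b'\approx8+\frac{8\ep^2}{3\la^3},\qquad |b|\lec\sqrt\zeta.
\end{equation}
These two relations prevent $\zeta$ from staying near zero. The use of such a pair, with a virial term absorbing the quadratic errors, comes from \cite{JL,R}. We also use the Bogomol'nyi variable $u_r-r^{-1}\sin u$, whose linearized form is central in \cite{RS,RR}.

The new difficulty is that \eqref{fad} is quasilinear and energy-supercritical. In particular, the energy does not bound $S$ near the axis, and we have no stability theory which is uniform in $\ep$. We therefore do not compare $u_n$ with $u$ near the singular time. In Section 2 we derive \eqref{ode} from the conservation of energy and two multiplier identities. The multipliers are chosen so that all the contributions of $S$ are controlled by $E_0$, $K_\ep$, and the bound $\ep^2\lec\la^3$. In Section 3 we show that weak limits are wave maps away from concentration, and we conclude.

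\section{The analysis near a pair of bubbles}

In this section $u$ is a smooth solution of \eqref{fad} and $\de>0$ is small, depending only on $M$. We work on a time interval where
\begin{equation}\label{regime}
\ep<\de,\qquad E_\ep[u]\le4+M\ep^{2/3},\qquad\inf_{0<l<\de}\|u(t)-Q_l+Q\|_{L^\infty}<\de.
\end{equation}
Implicit constants depend only on $M$, and $o(1)$ tends to zero with $\de$, uniformly. For an interval $I$, $\|\cdot\|_I$ is the norm of $L^2(I,r\,dr)$ and
\[
\|f\|_{H(I)}=\|f_r\|_I+\|f/r\|_I+\|f\|_{L^\infty(I)}.
\]

\subsection{Coercivity of the energy}
Fix a smooth function $G$ which is constant on $(-\infty,1]$, strictly decreasing on $[1,2]$, zero on $[2,\infty)$, and satisfies $\int_0^\infty G(Q)\,dr=1$. We define the inner and outer scales by
\[
\la(t)=\int_0^{1/10}G(u(t,r))\,dr,\qquad\mu(t)=\tan\frac{u(t,1)}2.
\]
With $l$ as in \eqref{regime}, we have $u\le1$ on $(0,l/3]$, $u\ge2$ on $[3l,1/10]$, and $|u-Q_l|\le7\de$ in between. Hence $\la=l(1+O(\de))$. Also, $\mu=1+O(\de)$. We put
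\[
\rho=\sqrt{\la\mu},\qquad y=\frac r\la,\qquad\ell=|\log\la|,\qquad g=u-Q_\la,\qquad\tilde g=u-(\pi-Q_\mu),
\]
and
\[
D=u_r-\frac{\sin u}r,\qquad\tilde D=u_r+\frac{\sin u}r,\qquad d^2=\|D\|^2_{(0,\rho)}+\|\tilde D\|^2_{(\rho,\infty)}.
\]
We will often use the formulas
\[
r\p_rQ_\la=\sin Q_\la=\frac{2y}{1+y^2},\qquad\cos Q_\la=\frac{1-y^2}{1+y^2}.
\]

\begin{prop}\label{coer}
Under \eqref{regime}, we have $\ep^2\lec\la^3$ and
\begin{gather}
d^2+\|u_t\|^2+K_\ep+\|g\|^2_{H(0,\rho)}+\|\tilde g\|^2_{H(\rho,\infty)}\lec\la,\label{small}\\
\Big(\frac43-o(1)\Big)\frac{\ep^2}{\la^2}\le(8+o(1))\la+E_\ep-4.\label{sharpen}
\end{gather}
\end{prop}

\begin{proof}
On $(0,\rho)$ we have $|g|\lec\sqrt\de$ and
\begin{equation}\label{gode}
rg_r-ag=rD,\qquad a=\int_0^1\cos(Q_\la+\sigma g)\,d\sigma=\cos Q_\la+O(\sqrt\de).
\end{equation}
The functions $G(u)$ and $G(Q_\la)$ have the same integral over $(0,1/10)$, and they agree there outside $[\la/4,4\la]$. By the monotonicity of $G$, the function $g$ vanishes at some $r_1\in[\la/4,4\la]$. Therefore
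\[
g(r)=\int_{r_1}^rk(r,s)D(s)\,ds,\qquad k(r,s)=\frac{\sin Q_\la(r)}{\sin Q_\la(s)}\,e^{O(\sqrt\de)|\log(r/s)|}.
\]
For $s$ between $r_1$ and $r$, we have $k(r,s)\lec\min(r/s,s/r)^{1/2}$. Young's inequality for the measure $dr/r$, together with \eqref{gode}, gives $\|g\|_{H(0,\rho)}\lec d$. Moreover, $k(\rho,\sigma\rho)\to\sigma$ as $\de\to0$, for each $\sigma\in(0,1)$. By Cauchy--Schwarz and dominated convergence,
\[
g(\rho)^2\le\big(\tfrac12+o(1)\big)\|D\|^2_{(0,\rho)}.
\]

On $(\rho,\infty)$ we have $|\tilde g|\lec\sqrt\de$, $\tilde g(1)=0$, and
\[
r\tilde g_r-\big(\cos Q_\mu+O(\sqrt\de)\big)\tilde g=r\tilde D.
\]
The same argument gives $\|\tilde g\|_{H(\rho,\infty)}\lec d$ and $\tilde g(\rho)^2\le(\frac12+o(1))\|\tilde D\|^2_{(\rho,\infty)}$.

Let $\nu=\sqrt{\la/\mu}$. Since $\pi-Q_\la(\rho)=Q_\mu(\rho)=2\arctan\nu$, we have $g(\rho)=\tilde g(\rho)$. Adding the two bounds at $\rho$, we obtain
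\[
|\pi-u(\rho)|\le2\nu+\big(\tfrac12+o(1)\big)d.
\]
Completing the square on each side of $\rho$ yields the identity
\begin{equation}\label{bog}
E_\ep=4-2\big(1+\cos u(\rho)\big)+\frac12d^2+\frac12\|u_t\|^2+K_\ep.
\end{equation}
As $2(1+\cos u)\le(\pi-u)^2$, it follows that
\[
\big(\tfrac14-o(1)\big)d^2-(2+o(1))\,\nu d+\tfrac12\|u_t\|^2+K_\ep\le4\nu^2+E_\ep-4.
\]
This implies $d^2+\|u_t\|^2+K_\ep\lec\la+\ep^{2/3}$ and, after minimizing in $d$,
\[
K_\ep\le(8+o(1))\la+E_\ep-4.
\]

In particular, $\|g\|_{H(0,\rho)}=o(1)$. Now
\begin{equation}\label{KQ}
K_\ep[Q_\la]=\frac{\ep^2}{2\la^2}\int_0^\infty\frac{16y}{(1+y^2)^4}\,dy=\frac{4\ep^2}{3\la^2}.
\end{equation}
Restricting the integral $K_\ep[u]$ to $1/A\le y\le A$, with $A$ arbitrarily large, we find that $K_\ep[u]\ge(1-o(1))K_\ep[Q_\la]$. This proves \eqref{sharpen}. Thus $\ep^2\la^{-2}\lec\la+\ep^{2/3}$, which forces $\ep^{2/3}\lec\la$, and \eqref{small} follows.
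\end{proof}

We record three consequences. First, since $\|Q\|_{H(0,\rho)}+\|\pi-Q_\la\|_{H(\rho,\infty)}\lec\sqrt\la$,
\begin{equation}\label{dist}
\|\vec u-(Q_\la-Q,0)\|_{\HH}\lec\sqrt\la+|\mu-1|.
\end{equation}

Secondly, we measure the radiation at the scale of the inner bubble by
\[
\N^2=\frac1\la\int_0^\rho\omega\,(u_t^2+D^2)\,r\,dr,\qquad\omega=\frac{y^4}{(1+y^2)^3}.
\]
Because $\la'=\int_{\la/4}^{4\la}G'(u)u_t\,dr$, we have
\begin{equation}\label{lap}
|\la'|\lec\sqrt\la\,\N,\qquad\N\lec1.
\end{equation}

Finally, $\int_1^2u\,dr$ equals $\int_1^2(\pi-Q_\mu)\,dr+O(\sqrt\la)$ and its time derivative is $O(\sqrt\la)$. Hence, for $s<t$,
\begin{equation}\label{mup}
|\mu(t)-\mu(s)|\lec\sqrt{\la(t)}+\sqrt{\la(s)}+\int_s^t\sqrt\la\,dt'.
\end{equation}

\subsection{Estimating the local radiation}
Let $\vp(t,r)$ be $C^1$, zero for large $r$, and $O(r)$ at the axis. We multiply \eqref{fad} by $\vp$ and use $\int(\vp\sin u)_r\,dr=0$ to obtain
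\begin{equation}\label{mult}
\frac d{dt}\int(1+S)u_t\vp\,r\,dr=\int\Big[u_t\vp_t-D\Big(\vp_r-\frac{\cos u}r\,\vp\Big)\Big]r\,dr+\Sk[\vp],
\end{equation}
where
\[
\Sk[\vp]=\int\Big[S\,(u_t\vp_t-u_r\vp_r)+\frac12S_u\,(u_t^2-u_r^2)\,\vp\Big]r\,dr.
\]
From now on, $\chi$ is a fixed smooth nonincreasing function which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.

\begin{prop}\label{led}
There is a $C^1$ function $V(t)$ such that
\[
|V|\lec\la^{3/4},\qquad V'\ge\N^2-C\ell^{-1}.
\]
\end{prop}

\begin{proof}
We take $\vp=\al D$ in \eqref{mult}, with
\[
\al=yfh,\qquad f=\frac{y^2}{1+y^2},\qquad h=\chi\Big(\frac{8\log y}\ell\Big),
\]
and set $V=-\int(1+S)\al u_tD\,r\,dr$. The function $h$ equals $1$ for $r\le\la^{7/8}$, vanishes for $r\ge\la^{3/4}$, and satisfies $|rh_r|\lec\ell^{-1}$. Thus all integrals in this proof are over $(0,\rho)$. With $\beta=\al/r$, \eqref{lap} and $\ep^2\lec\la^3$ give
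\begin{equation}\label{albd}
\al\le\la^{-1/4}f,\quad|\al_t|\lec\la^{-3/4}f,\quad|\al_r|+\beta+r|\beta_r|\lec\frac f\la,\quad\frac{\ep^2f}{r^2}\lec\la.
\end{equation}
By \eqref{small}, we infer that $|V|\lec\la^{3/4}$. Likewise, the terms of \eqref{mult} containing $\al_t$, whose sum is $\int(1+S)\al_tu_tD\,r\,dr$, are $O(\la^{1/4})$.

Since $D_t=u_{tr}-r^{-1}u_t\cos u$, an integration by parts turns the rest of the first integral on the right of \eqref{mult} into
\[
-\int\Big[\Big(\frac{r\al_r+\al}2+\al\cos u\Big)u_t^2+\Big(\frac{r\al_r-\al}2-\al\cos u\Big)D^2\Big]dr.
\]
Here $r\al_r=(2+\cos Q_\la)\al+O(y/\ell)$ and $\cos u=\cos Q_\la+O(\sqrt\la)$. Using \eqref{small}, this expression equals
\[
-\int\al\Big[\frac32(1+\cos Q_\la)u_t^2+\frac12(1-\cos Q_\la)D^2\Big]dr+O(\ell^{-1}).
\]
The coefficients of $u_t^2$ and $D^2$ in the integrand are both at least $yh\omega$, and $\omega\le\la^{1/4}$ wherever $h\ne1$. So the expression is at most $-\N^2+C\ell^{-1}$.

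It remains to treat the part $\Sigma$ of $\Sk[\vp]$ which does not contain $\al_t$. We write $\vp=\al u_r-\beta\sin u$. The terms with second derivatives are $\frac12r\al S\,\p_r(u_t^2-u_r^2)$. When we integrate them by parts, using $\p_rS=S_uu_r-2S/r$, the terms which are cubic in the derivatives of $u$ cancel. This leaves
\[
\Sigma=\int S\Big[-\al_ru_r^2-\Big(\frac{\al_r-\beta}2+2\beta\cos u\Big)(u_t^2-u_r^2)+\beta_ru_r\sin u\Big]r\,dr.
\]
The equation was not used in this computation. Hence the right-hand side vanishes if $\vec u$ is replaced by $(Q_\la,0)$, for which $\al D=0$.

By \eqref{albd}, each term of $\Sigma$ is the integral against $r\,dr$ of a product of three kinds of factors: a uniformly bounded function of $r$, a trigonometric polynomial in $u$, and two of the functions $u_t$, $u_r$, $r^{-1}\sin u$. Consequently,
\[
|\Sigma|\lec\|g\|_{H(0,\rho)}+\|u_t\|\lec\sqrt\la,
\]
which finishes the proof.
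\end{proof}

\subsection{Estimating the force on the inner bubble}
Let
\[
R=\la^{1/2}\ell^{1/8},\qquad\chi_R=\chi(r/R),\qquad\psi=-\p_\la Q_\la=\frac{\sin Q_\la}\la=\frac{1-\cos Q_\la}r,
\]
and define
\[
\zeta=\int\chi_R\,(\pi-u+\sin u)\,dr,\qquad b=-\int(1+S)\,u_t\,\psi\chi_R\,r\,dr.
\]

\begin{prop}\label{force}
The following estimates hold:
\begin{gather}
\zeta=2\la\ell+O(\la\ell^{1/4}),\qquad|b|\lec\sqrt{\la\ell},\qquad|\zeta'-b|\lec\sqrt\la\,\ell^{1/4},\label{zeta}\\
b'=\frac8\mu+\frac{8\ep^2}{3\la^3}+O\big(\N^{1/2}+\ell^{-1/8}\big).\label{bprime}
\end{gather}
\end{prop}

\begin{proof}
Put $\vp=\psi\chi_R$. On $(\rho,2R)$ we have $g=(\pi-Q_\la)-Q_\mu+\tilde g$. Together with \eqref{small} and $|D|\le|g_r|+|g|/r$, this gives
\begin{equation}\label{gR}
\|g\|_{H(0,2R)}+\|D\|_{(0,2R)}\lec R.
\end{equation}
We also note that $\|\psi\|^2_{(0,2R)}\lec\ell$ and $|\p_t\chi_R|\lec\la^{-1}|\la'|\,{\bf 1}_{[R,2R]}$.

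For $y\ge1$ we have $\pi-Q_\la+\sin Q_\la=4/y+O(y^{-3})$. Hence
\[
\zeta=4\la\log(R/\la)+O(R^2)=2\la\ell+O(\la\ell^{1/4}).
\]
By Cauchy--Schwarz and $\psi\le1/\la$,
\[
\Big|\int Su_t\vp\,r\,dr\Big|\lec\sqrt{K_\ep}\ \frac\ep\la\,\Big\|\frac{\sin u}r\Big\|\lec\la,
\]
so $|b|\lec\sqrt{\la\ell}$. Next, $\zeta'-b$ is the sum of the last integral and
\[
\int\chi_R(\cos u-\cos Q_\la)u_t\,dr+\int\p_t\chi_R\,(\pi-u+\sin u)\,dr.
\]
By \eqref{gR} and \eqref{lap}, these two terms are $O(R\sqrt\la)$ and $O(\la^{-1/2}R^2)$, respectively. This proves \eqref{zeta}.

Since $r\psi_r=\psi\cos Q_\la$, the identity \eqref{mult} reads $b'=I_1+I_2+I_3-\Sk[\vp]$, where
\begin{gather*}
I_1=-\int u_t\vp_t\,r\,dr,\qquad I_2=\int D\,(\cos Q_\la-\cos u)\,\vp\,dr,\\
I_3=\int D\,\psi\,\p_r\chi_R\,r\,dr.
\end{gather*}

For $I_1$, we use $r|\vp_t|\lec\la^{-1}|\la'|(\sin^2Q_\la+{\bf 1}_{[R,2R]})$ to get
\[
|I_1|\lec\la^{-1}|\la'|\,\|u_t\|\lec\N.
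\]

For $I_2$, we use $|\cos Q_\la-\cos u|\le|g|\sin Q_\la+g^2$. On $(\rho,2R)$ this is $O(R^2)$, so that interval contributes $O(R^3/\rho)$. The interval $(0,\rho)$ contributes at most a multiple of
\[
\la^{-1/2}\int_0^\rho|D|\sin^2Q_\la\,dr+\int_0^\rho|D|\sin Q_\la\,dr.
\]
The second term is $O(\sqrt\la)$. As $\omega^{-1/2}\sin^4Q_\la$ has a bounded integral against $dr/r$, the first is bounded by a multiple of
\[
\la^{-1/2}\Big(\int_0^\rho\omega^{1/2}D^2\,r\,dr\Big)^{1/2}\le\la^{-1/2}\big(\sqrt\la\,\N\,d\big)^{1/2}\lec\N^{1/2}.
\]

The term $I_3$ carries the force exerted by the outer bubble. On $[R,2R]$,
\[
r\psi=2+O(\la),\qquad D=\tilde D-\frac{2\sin(Q_\mu-\tilde g)}r=\tilde D-\frac4\mu+O\Big(\frac{\sqrt\la}R\Big).
\]
Since $\int\p_r\chi_R\,dr=-1$ and $\int|\tilde D\,\p_r\chi_R|\,dr\lec d/R$, we find that
\[
I_3=\frac8\mu+O(\ell^{-1/8}).
\]

Finally, we compare $\Sk[\vp]$ with the value $\Sk_Q[\vp]$ which it takes when $\vec u$ is replaced by $(Q_\la,0)$. Let $\eta=\la^{1/8}$. On $J=(0,\eta\la)$ we have $|\vp|/r+|\vp_r|+|\vp_t|\lec\la^{-2}$. By Cauchy--Schwarz, the part of $\Sk[\vp]$ over $J$ is bounded by a multiple of
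\[
\frac\ep{\la^2}\sqrt{K_\ep}\,\Big(\|u_t\|_J+\|u_r\|_J+\Big\|\frac{\sin u}r\Big\|_J\Big)\lec\frac\ep{\la^{3/2}}\,(\eta+\sqrt\la)\lec\eta.
\]
By \eqref{KQ}, the same bound holds for $\Sk_Q[\vp]$. For $r\ge\eta\la$ we use
\[
\frac{\ep^2}{r^2}\lec\frac\la{\eta^2},\qquad\|\vp\|_{L^\infty}+\|\vp_r\|+\|\vp_t\|\lec\frac1\la.
\]
There the two integrals differ by at most a multiple of
\[
\eta^{-2}\big(\|g\|_{H(0,2R)}+\|u_t\|\big)\lec\eta^{-2}R\lec\eta.
\]
Removing the cutoff $\chi_R$ changes $\Sk_Q[\vp]$ by $O(\ep^2R^{-2}\la^{-1})=O(\la)$. Lastly, $-\Sk_Q[\psi]$ is the first variation of $K_\ep$ at $Q_\la$ in the direction $\psi=-\p_\la Q_\la$. By \eqref{KQ}, it equals $8\ep^2/(3\la^3)$. This proves \eqref{bprime}.
\end{proof}

\section{Passing to the limit}

\subsection{Convergence in the absence of concentration}
We need the resolvent estimate of Kato--Yajima \cite{KY}, which in $\R^4$ states that
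\begin{equation}\label{ky}
\sup_{z\notin[0,\infty)}\big\||x|^{-1}(-\Delta-z)^{-1}|x|^{-1}\big\|_{L^2\to L^2}<\infty.
\end{equation}
Throughout this section, $u_n$ are smooth solutions with coupling constants $\ep_n\to0$.

\begin{prop}\label{comp}
There is $\eta_0>0$ with the following property. Let $J$ be a compact interval. Assume that $\vec u_n$ is bounded in $L^\infty(J;\HH)$ and that $|u_n|\le\eta_0$ on $J\times(0,r_0)$ for some $r_0>0$. Then, along a subsequence, $\vec u_n(t)\rightharpoonup\vec u(t)$ in $\HH$ for all $t\in J$, where $u$ is a wave map. If in addition $E_{\ep_n}[u_n]\to E_0[u]$, then the convergence holds in $C(J;\HH)$.
\end{prop}

\begin{proof}
On compact subsets of $\{r>0\}$, the coefficients $S$ and $S_u$ are $O(\ep_n^2)$. We apply \eqref{mult} with $\vp\in C_0^\infty(0,\infty)$ and use the Arzel\`a--Ascoli theorem. This gives a subsequence such that $\vec u_n(t_n)\rightharpoonup\vec u(t)$ whenever $t_n\to t$, and $u_n\to u$ locally uniformly in $\{r>0\}$. The limit $\vec u$ is weakly continuous and solves the wave map equation for $r>0$. Thus $v=u/r\in L^\infty(J;\dot H^1(\R^4))$ satisfies
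\[
v_{tt}-\Delta v=r^{-3}\big(u-\tfrac12\sin2u\big).
\]
This holds across the axis as well, because the right-hand side is $O(|v|^3)$ and a point of $\R^4$ has zero capacity.

Fix $s\in J$, and let $\hat u$ be the wave map with data $\vec u(s)$ at time $s$. After decreasing $r_0$, we may assume that $|\hat u|\le\eta_0$ for $r<r_0$ and $t$ near $s$. The function $w=(u-\hat u)/r$ has zero Cauchy data at time $s$ and satisfies
\[
|w_{tt}-\Delta w|\le2W^2|w|,\qquad W=\frac{\eta_0}{|x|}+\frac1{r_0}.
\]
By Hardy's inequality and the bound on $w_t$, we have $Ww\in L^\infty_tL^2_x$.

For $z=(\sigma+i\gamma)^2$, with $\sigma\in\R$ and $\gamma\ge1$, we have $\big||\xi|^2-z\big|\ge\gamma\max(\gamma,|\xi|)$. Hardy's inequality and \eqref{ky} then give
\[
\|W(-\Delta-z)^{-1}W\|_{L^2\to L^2}\le C\eta_0^2+C(r_0)\gamma^{-1}\le\frac14,
\]
provided that $\eta_0$ is a small absolute constant and $\gamma$ is large. Take a short interval $[s,s']\subset J$ and extend $w_{tt}-\Delta w$ by zero outside it. Applying Plancherel's theorem in $t$ to Duhamel's formula, we obtain
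\[
\|e^{-\gamma t}Ww\|_{L^2([s,s']\times\R^4)}\le\frac12\,\|e^{-\gamma t}Ww\|_{L^2([s,s']\times\R^4)}.
\]
So $w=0$ there, and the same is true to the left of $s$. As $s$ was arbitrary, $u$ is a wave map on $J$.

Suppose now that the energies converge, and let $t_n\to t$. At time $t_n$, the functions $\p_tu_n$, $\p_ru_n$, $r^{-1}\sin u_n$ converge weakly in $L^2(r\,dr)$. Since $E_0[u]$ is conserved and $K_{\ep_n}\ge0$, they converge strongly. Recall the classical bound (cf.\ \cite{SS,GNZ})
\begin{equation}\label{ptw}
\int_0^{|u(r)|}|\sin\sigma|\,d\sigma\le\min\big\{E_0[u;(0,r)],\,E_0[u;(r,\infty)]\big\},
\end{equation}
where $E_0[u;I]$ is the part of the energy located in $I$. It shows that $|u_n|\le2|\sin u_n|$ at time $t_n$, outside a fixed compact subset of $(0,\infty)$. Hence $u_n(t_n)/r$ converges strongly too.
\end{proof}

\begin{prop}\label{reg}
Let $u$ be a wave map with maximal interval $I$, and let $t_0\in I$. If $\vec u_n(t_0)\to\vec u(t_0)$ in $\HH$ and $E_{\ep_n}[u_n]\to E_0[u]$, then $\vec u_n\to\vec u$ in $C(J;\HH)$ for every compact interval $J\subset I$.
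\end{prop}

\begin{proof}
We may assume that $t_0\in J$. Since $\vec u(J)$ is compact in $\HH$, there is $r_0$ such that the energy of $u(t)$ outside $[2r_0,1/r_0]$ is as small as we wish, for all $t\in J$. The hypotheses imply that $K_{\ep_n}[u_n(t_0)]\to0$. So, for large $n$, the full energy of $u_n(t_0)$ is equally small outside this interval.

The energy flux $r(1+S)u_tu_r$ is bounded in absolute value by the energy density. By the energy inequality on cones and \eqref{ptw}, we get $|u_n|\le\eta_0$ for $|t-t_0|\le r_0$ and $r\notin[r_0,r_0+1/r_0]$. As \eqref{ptw} also bounds $u_n$ uniformly, $\vec u_n$ is bounded in $\HH$ at these times. Proposition \ref{comp} and the uniqueness of wave maps give the convergence on $J\cap[t_0-r_0,t_0+r_0]$. Finitely many steps of length $r_0$ cover $J$.
\end{proof}

\subsection{The bounce and the end of the argument}
\begin{proof}[Proof of Theorem \ref{main}]
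Recall that $T=0$ and $\iota=\mu_0=1$. By \eqref{hyp}, $E_{\ep_n}[u_n]\to4$. Proposition \ref{reg} then shows that $\vec u_n\to\vec u$, locally uniformly on $(-\infty,0)$. In view of \eqref{rod}, there are $t_n\to0$ and $l_n\to0$ such that
\begin{equation}\label{start}
\|u_n(t_n)-Q_{l_n}+Q\|_{L^\infty}\to0.
\end{equation}

\emph{Step 1: the solutions stay near a pair of bubbles.}
Fix $\de$ as in Section 2, and consider the maximal open interval around $t_n$ on which $u_n$ satisfies \eqref{regime}. At time $t_n$ we have $\la_n\to0$ and $\mu_n\to1$. By \eqref{lap} and \eqref{zeta}, the functions $\sqrt{\la_n}$ and $\sqrt{\zeta_n}$ are uniformly Lipschitz. Using also \eqref{mup} and \eqref{dist}, we obtain, for $|t|\le1$ in this interval,
\begin{equation}\label{up}
\sqrt{\la_n}+\sqrt{\zeta_n}+|\mu_n-1|+\|\vec u_n-(Q_{\la_n}-Q,0)\|_{\HH}\le C|t|+\theta_n,
\end{equation}
where $\theta_n\to0$. For small $|t|$ and large $n$, this improves the last condition in \eqref{regime}. By continuity, there is $\tau>0$ such that \eqref{regime} and \eqref{up} hold on $[-\tau,\tau]$ for all large $n$. Passing to a subsequence, we may assume that $\la_n\to\bar\la$ uniformly there, with $\bar\la$ continuous and $\bar\la(0)=0$.

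\emph{Step 2: the bubble leaves the origin at once.}
We decrease $\tau$ as needed, independently of $n$. Fix $0<|t|\le\tau$ and put $L=\big|\log|t|\big|$. For large $n$, we have $\la_n\lec t^2$ and $\ell_n\ge L$ between $0$ and $t$. Proposition \ref{led} and H\"older's inequality give
\[
\Big|\int_0^t\N_n^2\,ds\Big|\lec|t|^{3/2}+\frac{|t|}L\lec\frac{|t|}L,\qquad\Big|\int_0^t\N_n^{1/2}\,ds\Big|\lec|t|L^{-1/4}.
\]
Integrating \eqref{bprime}, and noting that $b_n(0)\to0$, we deduce that, for large $n$,
\begin{equation}\label{bint}
b_n(t)=8t+P_n(t)+O(|t|L^{-1/8}),\qquad P_n(t)=\int_0^t\frac{8\ep_n^2}{3\la_n^3}\,ds.
\end{equation}
Since $tP_n(t)\ge0$, this and \eqref{zeta}, \eqref{up} imply
\begin{equation}\label{low}
7|t|+|P_n(t)|\le|b_n(t)|\lec\sqrt{\la_n(t)\ell_n(t)}\lec|t|.
\end{equation}
Therefore $\bar\la(t)>0$ for $0<|t|\le\tau$.

\emph{Step 3: the rate.}
If $s$ lies strictly between $0$ and $t$, then $\bar\la$ is bounded below between $s$ and $t$. Hence $P_n(t)-P_n(s)\to0$, while $\limsup|P_n(s)|\lec|s|$ by \eqref{low}. Letting $s\to0$, we see that $P_n(t)\to0$.

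By \eqref{zeta} and \eqref{up}, for large $n$ we have $|\zeta_n'-b_n|\lec|t|L^{-1/4}$ between $0$ and $t$. The functions $b_n$ are uniformly bounded, so \eqref{bint} and Fatou's lemma yield
\[
\limsup_{n\to\infty}|\zeta_n(t)-4t^2|\lec t^2L^{-1/8}.
\]
By \eqref{zeta}, $\bar\la|\log\bar\la|=2t^2(1+O(L^{-1/8}))$. It follows that
\begin{equation}\label{rate}
\lim_{t\to0}\ t^{-2}\,\big|\log|t|\big|\,\bar\la(t)=1.
\end{equation}

\emph{Step 4: the limit for $t>0$.}
On a compact interval $J\subset(0,\tau]$, the scales $\la_n$ are bounded below. By \eqref{up}, $\vec u_n$ is bounded in $L^\infty(J;\HH)$. If $C\tau<\eta_0/2$, then also $|u_n|\le\eta_0$ on $J\times(0,r_0)$, for some $r_0$ and all large $n$. Proposition \ref{comp} and a diagonal argument produce a wave map $U$ on $(0,\tau]$, which is the weak limit of a subsequence. By lower semicontinuity, $E_0[U]\le4$ and
\begin{equation}\label{Udist}
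\|\vec U(t)-(Q_{\bar\la(t)}-Q,0)\|_{\HH}\le C|t|.
\end{equation}
In particular, $\max_rU(t,r)\to\pi$ as $t\downarrow0$, and \eqref{ptw} gives $E_0[U]\ge4$. So $E_0[U]=4$ and the convergence is strong.

As $\|U(t)\|_H\to\infty$ when $t\downarrow0$, the map $U$ blows up backwards at $t=0$. By Theorem R, with time reversed, $U$ extends to $(0,\infty)$ and scatters. Proposition \ref{reg} extends the convergence to all compact subsets of $(0,\infty)$. Setting $U=u$ for $t<0$, we obtain i).

The bound \eqref{Udist} holds for $t<0$ as well. Since $\|Q_a-Q_{a'}\|_H\lec|\log(a/a')|$, \eqref{rate} proves ii).

\emph{Step 5: the smallest scale.}
The first part of iii) follows from \eqref{up} and Proposition \ref{coer}. Since $\bar\la$ vanishes only at $0$, the minimum of $\la_n$ is attained at times $s_n\to0$. By \eqref{up}, the condition \eqref{regime} holds at time $s_n$ with parameters $\de_n\to0$. If $E_{\ep_n}[u_n]\le4+o(\ep_n^{2/3})$, then \eqref{sharpen} shows that $x_n=\ep_n^{-2/3}\la_n(s_n)$ satisfies
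\[
\Big(\frac43-o(1)\Big)x_n^{-2}\le(8+o(1))\,x_n+o(1).
\]
Hence $\liminf x_n^3\ge1/6$, which is \eqref{minscale}.
\end{proof}

\begin{rem}\label{sharp}
Equality can hold in \eqref{minscale}. For $u=Q_l-Q$ we have $\pi-u(\sqrt l)=4\arctan\sqrt l$ and
\[
rD=\sin Q_l\,(1-\cos Q)-\sin Q\,(1-\cos Q_l),
\]
so $\|D\|^2_{(0,\sqrt l)}=8l+o(l)$. By the symmetry $r\mapsto l/r$, the same is true of $\|\tilde D\|^2_{(\sqrt l,\infty)}$. The identity \eqref{bog}, which is valid for any splitting point, gives
\[
E_\ep[(Q_l-Q,0)]=4-(8+o(1))\,l+(1+o(1))\frac{4\ep^2}{3l^2}\qquad\text{as }l\to0.
\]
Take $l_n=(\ep_n^2/6)^{1/3}$, and let $u_n$ have the data $(Q_{l_n}-Q,0)$ at $t=0$, cut off at a sufficiently large radius. Then $E_{\ep_n}[u_n]=4+o(\ep_n^{2/3})$ and \eqref{start} holds with $t_n=0$. These are the only facts used in Steps 1--4 to construct the limit for $t>0$. Since $u_n$ is even in $t$, a subsequence converges to a minimal blow-up solution with $\mu_0=1$, followed by its mirror image in time. This subsequence satisfies \eqref{hyp}, and $\la_n(0)/l_n\to1$.
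\end{rem}

\begin{thebibliography}{99}

\bibitem{CKLS}
R.~C\^ote, C.~E. Kenig, A.~Lawrie, and W.~Schlag, \emph{Characterization of large energy solutions of the equivariant wave map problem: I}, Amer. J. Math. \textbf{137} (2015), 139--207.

\bibitem{C}
M.~Creek, \emph{Large-data global well-posedness for the $(1+2)$-dimensional equivariant Faddeev model}, preprint, 2013.

\bibitem{F}
L.~D. Faddeev, \emph{Some comments on the many-dimensional solitons}, Lett. Math. Phys. \textbf{1} (1976), 289--293.

\bibitem{GG}
D.-A. Geba and M.~G. Grillakis, \emph{Large data global regularity for the $2+1$-dimensional equivariant Faddeev model}, Differential Integral Equations \textbf{32} (2019), 169--210.

\bibitem{GNZ}
D.-A. Geba, K.~Nakanishi, and X.~Zhang, \emph{Sharp global regularity for the $2+1$-dimensional equivariant Faddeev model}, Int. Math. Res. Not. (2015), 11549--11565.

\bibitem{JL}
J.~Jendrej and A.~Lawrie, \emph{Two-bubble dynamics for threshold solutions to the wave maps equation}, Invent. Math. \textbf{213} (2018), 1249--1325.

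\bibitem{JLR}
J.~Jendrej, A.~Lawrie, and C.~Rodriguez, \emph{Dynamics of bubbling wave maps with prescribed radiation}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022), 1135--1198.

\bibitem{KY}
T.~Kato and K.~Yajima, \emph{Some examples of smooth operators and the associated smoothing effect}, Rev. Math. Phys. \textbf{1} (1989), 481--496.

\bibitem{KST}
J.~Krieger, W.~Schlag, and D.~Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. \textbf{171} (2008), 543--615.

\bibitem{M1}
F.~Merle, \emph{On uniqueness and continuation properties after blow-up time of self-similar solutions of nonlinear Schr\"odinger equation with critical exponent and critical mass}, Comm. Pure Appl. Math. \textbf{45} (1992), 203--254.

\bibitem{M2}
F.~Merle, \emph{Limit behavior of saturated approximations of nonlinear Schr\"odinger equation}, Comm. Math. Phys. \textbf{149} (1992), 377--414.

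\bibitem{RR}
P.~Rapha\"el and I.~Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{115} (2012), 1--122.

\bibitem{RS}
I.~Rodnianski and J.~Sterbenz, \emph{On the formation of singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. \textbf{172} (2010), 187--242.

\bibitem{R}
C.~Rodriguez, \emph{Threshold dynamics for corotational wave maps}, Anal. PDE \textbf{14} (2021), 2123--2161.

\bibitem{SS}
J.~Shatah and M.~Struwe, \emph{Geometric wave equations}, Courant Lecture Notes in Mathematics, vol.~2, Amer. Math. Soc., Providence, RI, 1998.

\bibitem{Sk}
T.~H.~R. Skyrme, \emph{A non-linear field theory}, Proc. Roy. Soc. London Ser. A \textbf{260} (1961), 127--138.

\bibitem{St85}
M.~Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}, Comment. Math. Helv. \textbf{60} (1985), 558--581.

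\bibitem{St}
M.~Struwe, \emph{Equivariant wave maps in two space dimensions}, Comm. Pure Appl. Math. \textbf{56} (2003), 815--823.

\bibitem{T}
P.~Topping, \emph{Reverse bubbling and nonuniqueness in the harmonic map flow}, Int. Math. Res. Not. (2002), 505--520.

\end{thebibliography}

\end{document}
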